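# A Banach space whose algebra of operators is reflexive

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite-dimensional Banach space $X$ such that $\mathcal L(X)$ is reflexive. The space $X$ is reflexive, and every operator on it is a scalar multiple of the identity plus a compact operator. We also construct superreflexive spaces $E,Y$ such that every operator from $E$ to $Y$ attains its norm, although not every such operator is compact.

## 1. Introduction

Spaces are real unless stated otherwise. We write $\mathcal L$ and $\mathcal K$ for the bounded and the compact operators.

**Known results.** Let $E,Y$ be reflexive, and suppose one of them has the approximation property. Holub [12] proved that the following are equivalent:

- every operator $E\to Y$ is compact;
- every operator $E\to Y$ attains its norm;
- $\mathcal L(E,Y)$ is reflexive.

Mujica [16] weakened the hypothesis to the compact approximation property. Dantas, Jung and Martínez-Cervantes [6] weakened it to the bounded compact approximation property of the pair. It is an old question whether $\mathcal L(X)$ can be reflexive for an infinite-dimensional $X$; see the account of September 2026 in [5]. Motakis and Pelczar-Barwacz [15] showed that the quotient $\mathcal L(X)/\mathcal K(X)$ can be infinite-dimensional and reflexive.

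Argyros and Haydon [2] constructed the first infinite-dimensional space on which every operator is scalar plus compact. Their space is not reflexive, and neither is any later example known to me. On the reflexive Gowers–Maurey space [9], every operator is scalar plus strictly singular, but some strictly singular operators are not compact [1]. Argyros and Motakis [3] constructed a reflexive scalar-plus-strictly-singular space on which every product of three strictly singular operators is compact.

**New results.**

**Theorem A.** *There is an infinite-dimensional separable reflexive space $X$ such that $\mathcal L(X)=\mathbb R I\oplus\mathcal K(X)$ and $\mathcal L(X)$ is reflexive.*

**Theorem B.** *There is an infinite-dimensional reflexive space with a Schauder basis on which every operator is scalar plus compact.*

**Theorem C.** *There are separable superreflexive spaces $E,Y$ and a noncompact operator $J:E\to Y$ such that $\mathcal L(E,Y)=\mathbb RJ\oplus\mathcal K(E,Y)$, this space is reflexive, and every operator from $E$ to $Y$ attains its norm.*

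Theorems A and B also hold over $\mathbb C$, since every operator on a complexification has the form $S+iT$ with $S,T$ real. We do not settle Ostrovskii's problem [5, Problem A], which asks for an infinite-dimensional space all of whose operators into itself attain their norms.

**Method and credit.** Our starting point is the argument of Han and Kim [10, Theorem 3.1]. They split a maximizing sequence into its weak limit and a weakly null part, which compact operators do not see. They then control that part by an asymptotic inequality, property strict $(M)$.

We build spaces in which the weakly null part contributes only one scalar. For Theorem A we represent that scalar by a tensor. For Theorem C we force it to vanish by an inequality of strict $(M)$ type.

The norm in Theorems A and B combines the coding of Maurey–Rosenthal [14] and Gowers–Maurey [9] with the increasing-weight constraints of Argyros–Motakis [4], which develop a method of Odell and Schlumprecht. Testing compactness on a special class of sequences follows [2]. The main new ingredient is Lemma 4.1, which makes such a test possible without $\mathcal L_\infty$ structure. Section 6 uses the trace method of Enflo [8] and Davie [7].

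## 2. The weakly null part

Let $E,E'$ be reflexive. Identify bounded bilinear forms on $E\times E'$ with $\mathcal L(E,E'^*)=(E\widehat\otimes_\pi E')^*$. A form $b$ corresponds to a compact operator exactly when $b(x_n,y_n)\to0$ for all weakly null sequences $(x_n),(y_n)$.

Consequently, if $b-\lambda\beta$ is compact and $x_n\to x$, $y_n\to y$ weakly, then
$$b(x_n,y_n)=b(x,y)+\lambda\beta(x_n-x,y_n-y)+o(1).\tag{2.1}$$

**Lemma 2.1.** *Suppose there are a bounded form $\beta$ and a tensor $\tau\in E\widehat\otimes_\pi E'$ such that $b-\langle b,\tau\rangle\beta$ is compact for every bounded form $b$. Then $\mathcal L(E,E'^*)$ is reflexive.*

*Proof.* Given $x_n\in B_E$ and $y_n\in B_{E'}$, pass to a subsequence with weak limits $x,y$ and with $\beta(x_n-x,y_n-y)\to t$. By (2.1), $x_n\otimes y_n\to x\otimes y+t\tau$ weakly. By the Eberlein–Šmulian and Krein theorems, the closed convex hull of $\{x\otimes y:x\in B_E,\ y\in B_{E'}\}$ is weakly compact. This hull is the unit ball of $E\widehat\otimes_\pi E'$. ∎

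## 3. The norm

Let $(F_n)_{n\ge1}$ be finite-dimensional normed spaces. Let $\mathcal C$ be the space of finitely supported sequences $x$ with $x(n)\in F_n$, and put
$$|x|_\infty=\max_n\|x(n)\|,\qquad |x|_1=\sum_n\|x(n)\|.$$
For an interval $I$ of integers, $Ix$ is the restriction of $x$ to $I$. The range $\operatorname{ran}x$ is the smallest interval containing $\operatorname{supp}x$. We write $x>p$ if $\operatorname{supp}x\subset(p,\infty)$, and $x<y$ if the supports are successive. The same notation applies to functionals. A sequence $(x_k)$ *escapes* if, for every $p$, eventually $x_k>p$.

Fix an infinite-dimensional linear subspace $D\subset\mathcal C$ with the following property.

> **(Cut)** For every $x\in D$ and $n\ge1$ there is $C_nx\in D$ such that $C_nx-[1,n)x$ is supported in $\{n,n+1\}$ and has $|\cdot|_1$-norm at most $4\|x(n)\|$.

The maps $C_n$ need not be linear. For $I=[a,b]$ with $a<b$, put $x_I=C_{b-1}x-C_ax$. If $I$ has at most one point, put $x_I=0$. Then
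$$x_I\in D,\qquad \operatorname{supp}x_I\subset I,\qquad |x_I-Ix|_1\le10|Ix|_\infty.\tag{3.1}$$

Set
$$m_1=2^{10},\qquad n_j=m_j^3,\qquad m_{j+1}=n_j^3,\qquad \delta_j=m_j/n_j=m_j^{-2}.$$
In each $B_{F_n^*}$ choose a countable dense symmetric set containing $0$. Let $W_\infty$ be the union of these sets, viewed as functionals on $\mathcal C$.

Consider the tuples $(j;f_1,\dots,f_r)$ with $j$ odd, $r\ge0$, and each $f_i$ in the rational span of $W_\infty$. There are countably many. Fix an injection $\sigma$ from these tuples to the even integers such that $\sigma(j;f_1,\dots,f_r)$ exceeds $j$ and every point of the supports of the $f_i$.

Given sets $W_1,W_2,\dots$ of functionals, let $W_{>p}$ be the rational convex hull of $W_\infty\cup\bigcup_{j>p}W_j$. A possibly empty sequence $f_1<\dots<f_d$ of nonzero functionals is called

- a *chain* if $f_1\in W_{>0}$ and $f_r\in W_{>\max\operatorname{supp}f_{r-1}}$ for $r>1$;
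- *$j$-special*, for odd $j$, if $d\le n_j$ and $f_r\in W_{\sigma(j;f_1,\dots,f_{r-1})}$ for all $r$.

Every special sequence is a chain. Let $(W_j)$ be the smallest family satisfying these two rules:

1. For even $j$, $W_j$ contains $m_j^{-1}\sum_r f_r$ for every chain of length at most $n_j$.
2. For odd $j$, $W_j$ contains $\pm m_j^{-1}I\sum_r f_r$ for every $j$-special sequence and every interval $I$.

By induction on the construction, these sets are symmetric and closed under restriction to intervals, and all coordinates of their elements have norm at most one. Subsequences of chains are chains. So are restrictions of chains to an interval, once zero terms are removed.

Define the seminorms
$$N_j(x)=\sup_{f\in W_j}f(x),\qquad \nu_p(x)=\sup_{f\in W_{>p}}f(x)=\max\Big\{|x|_\infty,\ \sup_{j>p}N_j(x)\Big\},$$
$$\gamma_d(x)=\sup\Big\{\sum_r|f_r(x)|:(f_r)\text{ is a chain of length at most }d\Big\}.$$
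Put $\|x\|=\nu_0(x)$. Let $\widetilde X$ be the completion of $\mathcal C$, and let $X_D$ be the closure of $D$ in $\widetilde X$. Interval projections are contractive for all these seminorms, and
$$\|x\|\le\gamma_d(x)\le|x|_1,\qquad N_j(x)\le\frac{\gamma_{n_j}(x)}{m_j}\quad\text{with equality for even }j.\tag{3.2}$$

Sections 3–5 prove the following.

**Theorem 3.1.** *The space $X_D$ is reflexive, and every operator on it is scalar plus compact.*

Theorem B is the case $F_n=\mathbb R$, $D=\mathcal C$.

**Lemma 3.2.** *If $x\in\mathcal C$, $x>p$ and $q=m_{p+1}$, then*
$$\gamma_d(x)\le2\|x\|+d\,\nu_q(x)\le2\|x\|+d\,\nu_p(x).\tag{3.3}$$

*Proof.* Take a chain and discard the terms supported in $[1,p]$. Bound by $\|x\|$ the first remaining term, and also the first term whose support goes beyond $q$. Terms after the latter belong to $W_{>q}$, so each contributes at most $\nu_q(x)$.

Every other term belongs to $W_{>p}$ and is supported in $[1,q]$. By (3.2), it contributes at most
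$$\nu_p([1,q]x)\le\max\{|x|_\infty,\ q|x|_\infty/m_{p+1}\}\le\nu_q(x).\qquad∎$$

**Lemma 3.3.** *If a bounded sequence $(z_k)\subset\mathcal C$ escapes and $\inf_p\limsup_k\nu_p(z_k)=0$, then $\|z_k\|\to0$.*

*Proof.* Let $a=\limsup_k\|z_k\|$. By (3.2) and (3.3), $\limsup_kN_i(z_k)\le a/2$ for each fixed $i$. Since the norm equals $\max(N_1,\dots,N_p,\nu_p)$, we get $a\le\max\{a/2,\limsup_k\nu_p(z_k)\}$ for every $p$. Thus $a=0$. ∎

## 4. The splitting lemma

**Lemma 4.1.** *Let $J$ be even, $2\le J\le p$, and $q=m_{p+1}$. Let $x\in D$ satisfy $x>p$ and $\|x\|\le1$. There is $y\in D$, supported in $\operatorname{ran}x$, such that*

- **(a)** $\nu_q(y)\le20\delta_J$ *and* $\gamma_{n_{J-1}}(y)\le100$;
- **(b)** $\gamma_{n_p}(x-y)\le202n_J$;
- **(c)** $N_i(x-y)\le N_i(x)+20\delta_J$ *for every* $i>J$.

*Proof.* We use induction on the cardinality of $\operatorname{ran}x$, simultaneously for all $J,p$. For $x=0$ take $y=0$. Write $\delta=\delta_J$.

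*Step 1: cutting $x$ into few pieces.* Put $p_0=p$. As long as possible, let $p_{s+1}$ be the least $t>p_s$ with $\nu_{p_s}((p_s,t]x)>\delta$. This gives points $p_1<\dots<p_R$ of $\operatorname{supp}x$, with $R\ge0$.

Functionals witnessing these inequalities, restricted to the intervals $(p_s,p_{s+1}]$, form a chain. If $R\ge n_J$, then $N_J(x)>n_J\delta/m_J=1$. Hence $R<n_J$.

Put $p_{R+1}=\infty$. For $0\le s\le R$, let $I_s=(p_s,p_{s+1})\cap\operatorname{ran}x$ and $x_s=x_{I_s}$. By construction, $\nu_{p_s}(I_sx)\le\delta$. With $v=x-\sum_sx_s$, (3.1) gives
$$\|x_s\|\le2,\qquad \nu_{p_s}(x_s)\le11\delta,\qquad |v|_1\le2n_J.\tag{4.1}$$

*Step 2: applying the induction hypothesis.* Choose a set $\Lambda$ of $n_J^2$ even integers in $(p,q]$. This is possible because $q=n_p^3$. Fix $l\in\Lambda$.

If $p_s<l$, put $b_{sl}=0$. If $p_s\ge l$, then $s\ge1$, so $I_s$ is strictly smaller than $\operatorname{ran}x$. In this case apply the induction hypothesis to $x_s/2$, with $(l,p_s)$ in place of $(J,p)$, and let $b_{sl}$ be twice the resulting vector.

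In both cases $b_{sl}\in D$ is supported in $I_s$, and
$$|b_{sl}|_\infty\le40\delta_l\le\delta,\qquad \gamma_{n_{l-1}}(b_{sl})\le200.\tag{4.2}$$
Put $y_l=\sum_s(x_s-b_{sl})$. The summands have disjoint supports, so $|y_l|_\infty\le12\delta$. For $i>l$ we have
$$N_i(x_s-b_{sl})\le
\begin{cases}
404\,n_l/m_{l+1},&i\le p_s,\\
12\delta,&p_s<i\le p_{s+1},\\
i/m_i,&p_{s+1}<i.
\end{cases}$$
The first line follows from the inductive (b) and (3.2). The second follows from (4.1), together with the inductive (c) when $p_s\ge l$. The third holds because in that case $|x_s-b_{sl}|_1\le i$.

The middle case occurs for at most one $s$. The other two bounds are at most $\delta/n_J$, and there are at most $n_J$ summands. Therefore
$$\nu_l(y_l)\le13\delta.\tag{4.3}$$
Also $x-y_l=v+\sum_sb_{sl}$, so (4.1) and (4.2) give
$$\gamma_{n_{l-1}}(x-y_l)\le202n_J.\tag{4.4}$$
It follows that
$$N_i(x-y_l)\le
\begin{cases}
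202n_J/m_{J+1}\le\delta,&J<i<l,\\
202n_J,&i=l,\\
N_i(x)+13\delta,&i>l.
\end{cases}\tag{4.5}$$

*Step 3: averaging.* The only large bound in (4.5) occurs at $i=l$. To remove it, put
$$y=\frac1{n_J^2}\sum_{l\in\Lambda}y_l.$$
Then (4.3) gives the first part of (a), and (4.4) gives (b). Since $202n_J/n_J^2\le\delta$, (4.5) gives (c).

By (c), $N_i(y)\le3$ for $i>J$. For $i\le J$, (3.2) and (3.3) give
$$N_i(y)\le\frac{2\|y\|+20n_i\delta}{m_i}\le\frac{\|y\|}{2}+20.$$
Hence $\|y\|\le40$. Using (3.3) again, $\gamma_{n_{J-1}}(y)\le80+20n_{J-1}\delta\le100$. ∎

Call a sequence $(y_k)\subset D$ *pure* if it escapes and
$$\sup_d\limsup_k\gamma_d(y_k)<\infty.$$
Call it *small* if, in addition, this supremum is less than one. Pure sequences are bounded and form a linear space. Their subsequences are pure. Write $D_p=\{x\in D:x>p\}$.

**Corollary 4.2.** *Let $S$ be an operator from $X_D$ to a Banach space such that $\|Sy_k\|\to0$ for every pure sequence. Then $\|S|_{D_p}\|\to0$, and $S$ is compact.*

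*Proof.* The numbers $\varepsilon(d)=\sup\{\|Sy\|:y\in D_d,\ \gamma_d(y)\le1\}$ tend to zero, since otherwise some pure sequence would violate the hypothesis. For even $J\le p$, Lemma 4.1 gives
$$\|S|_{D_p}\|\le100\,\varepsilon(J)+202n_J\,\varepsilon(p).$$
Let $p\to\infty$ and then $J\to\infty$.

Finally, $S^*$ maps the dual unit ball to within $\|S|_{D_p}\|$ of the finite-dimensional space $D_p^\perp\subset X_D^*$. So $S^*$, and hence $S$, is compact. ∎

## 5. Proof of Theorem 3.1

**Lemma 5.1.** *Let $(y_k)$ be a small pure sequence and let $j\ge1$. There are sets $A$ of $n_j$ indices, with $\min A$ arbitrarily large, such that $x=\delta_j\sum_{k\in A}y_k$ satisfies*
$$x>j,\qquad\|x\|\le1,\qquad N_i(x)\le3/m_{\min(i,j)}\quad(i\ne j).$$

*Proof.* Successively choose terms $z_1,\dots,z_{n_j}$ of the sequence and integers $j=a_0<a_1<\dots<a_{n_j}$ with
$$\operatorname{supp}z_r\subset(a_{r-1},a_r],\qquad \gamma_{n_{a_{r-1}}}(z_r)\le1.$$
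Put $z=\sum_r z_r$ and $x=\delta_jz$. If $i\le a_{r-1}$, then $N_i(z_r)\le1/m_i$. In particular $N_j(x)\le1$.

Let $i>j$. The terms with $a_r<i$ have total $|\cdot|_1$-norm at most $i$, and at most one term has $a_{r-1}<i\le a_r$. So $N_i(z)\le1+(n_j+i)/m_i\le2$. Hence $\nu_j(x)\le2\delta_j$.

For $i<j$, (3.3) now gives $N_i(x)\le(2\|x\|+1)/m_i$. Thus $\|x\|\le1$, and the remaining estimate follows. ∎

**Lemma 5.2.** *Bounded coordinatewise null sequences in $X_D$ are weakly null, and $X_D$ is reflexive.*

*Proof.* By Lemma 5.1, every subsequence of a pure sequence has averages of arbitrarily small norm. Thus pure sequences are weakly null. Corollary 4.2 then gives $\|f|_{D_p}\|\to0$ for every $f\in X_D^*$.

The restriction map from $D$ onto the finite-dimensional space $[1,p]D=[1,p]X_D$ has a linear right inverse. So the distances from $D_p$ of the terms of a coordinatewise null sequence in $X_D$ tend to zero. This proves the first assertion.

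A bounded sequence in $X_D$ has a subsequence converging coordinatewise to a formal sequence $x$ with $\sup_n\|[1,n]x\|<\infty$. It remains to show that $x\in X_D$.

Suppose $([1,n]x)_n$ is not Cauchy. Then there are successive intervals $I_k$ with $\inf_k\|I_kx\|>0$. By Lemma 3.3, there is $c>0$ with $\limsup_k\nu_p(I_kx)>c$ for every $p$. We can therefore choose arbitrarily long chains whose terms all exceed $c$ on $x$. This gives $\sup_n\|[1,n]x\|\ge cn_j/m_j$ for all even $j$, a contradiction. Hence $x\in\widetilde X$.

Choose $x^{(n)}\in D$ agreeing with $x$ on $[1,n]$. By (Cut),
$$\|C_nx^{(n)}-[1,n)x\|\le4\|x(n)\|\to0.$$
Thus $x\in X_D$. ∎

**Lemma 5.3.** *If $T\in\mathcal L(X_D)$ and $(y_k)$ is pure, then $\operatorname{dist}(Ty_k,\mathbb Ry_k)\to0$.*

*Proof.* Suppose not. After scaling and passing to a subsequence, $(y_k)$ is small and the distances are bounded below. Then $\|y_k\|$ is bounded below too. Since $(Ty_k)$ is weakly null, there is an escaping sequence $(z_k)\subset\mathcal C$ with $\|Ty_k-z_k\|\to0$.

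*Separating functionals.* Pass to a subsequence such that, for each $p$, the seminorms $(s,t)\mapsto\nu_p(sy_k+tz_k)$ converge uniformly on the unit circle of $\mathbb R^2$. Their limits decrease with $p$ to a seminorm, which is a norm by Lemma 3.3. Hence there is $c>0$ such that, for each $p$ and all sufficiently large $k$,
$$\nu_p(sy_k+tz_k)\ge2c|t|\qquad(s,t\in\mathbb R).$$
On the vectors supported in a finite interval $I$, the dual ball of $\nu_p$ is the closure of $\{If:f\in W_{>p}\}$. Apply Hahn–Banach in these spaces and pass to a further subsequence. We obtain successive intervals $I_k$ containing the supports of $y_k$ and $z_k$, and an infinite chain $(g_k)$ with $\operatorname{supp}g_k\subset I_k$, such that
$$|g_k(y_k)|\le2^{-k},\qquad g_k(z_k)\ge c,\qquad\|Ty_k-z_k\|\le2^{-k}.$$

*A special sequence.* Fix an odd $j\ge3$. Recursively, for $r=1,\dots,n_j$, put $j_r=\sigma(j;f_1,\dots,f_{r-1})$. Choose $A_r$ after the preceding sets by Lemma 5.1 with parameter $j_r$, and put
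$$x_r=\delta_{j_r}\sum_{k\in A_r}y_k,\qquad f_r=\frac1{m_{j_r}}\sum_{k\in A_r}g_k\in W_{j_r}.$$
The sequence $(f_r)$ is $j$-special. The $j_r$ are distinct and exceed $j$, and $\sum_r|f_r(x_r)|\le1$. Let $x=\sum_rx_r$. Testing with $m_j^{-1}\sum_rf_r$ gives
$$\|Tx\|\ge cm_j^2-1.\tag{5.1}$$

*The norm of $x$.* If $i>j$ and $i\ne j_r$, then $N_i(x_r)\le3/m_{j+1}=3/n_j^3$. Hence $\nu_j(x)\le2$.

Next take $h=\pm m_j^{-1}I\sum_sh_s\in W_j$, where $(h_s)$ is $j$-special, and put $i_s=\sigma(j;h_1,\dots,h_{s-1})$. In the sum $\sum_{s,r}|(Ih_s)(x_r)|$, the pairs with $i_s\ne j_r$ contribute at most $3n_j^2/n_j^3\le1$.

If $i_s=j_r$, injectivity of $\sigma$ gives $s=r$ and $h_t=f_t$ for all $t<r$. Thus $h_r=f_r$ for every such index $r$, except possibly the largest. Moreover, $If_r$ is $0$ or $f_r$ with at most two exceptions. These pairs therefore contribute at most $3+\sum_r|f_r(x_r)|\le4$.

So $N_j(x)\le5/m_j$, and $\nu_{j-1}(x)\le2$. For $i<j$, (3.3) gives $N_i(x)\le\|x\|/2+2m_{j-1}^2$. Hence $\|x\|\le m_j$. For large $j$, this contradicts (5.1) and the boundedness of $T$. ∎

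*Proof of Theorem 3.1.* Let $T\in\mathcal L(X_D)$. The identity is not compact, so Corollary 4.2 provides a pure sequence $(u_k)$ with $\inf_k\|u_k\|>0$. By Lemma 5.3, we may assume $Tu_k-\lambda u_k\to0$ for some $\lambda$.

Suppose $T-\lambda I$ is not compact. The same two results give a pure sequence $(y_k)$ with $\inf_k\|y_k\|>0$, and $\mu\ne\lambda$, such that $Ty_k-\mu y_k\to0$. Passing to a subsequence of $(u_k)$, arrange that $y_k<u_k$.

Apply Lemma 5.3 to $(y_k+u_k)$. For some $\kappa$ we obtain, along a subsequence,
$$(\mu-\kappa)y_k+(\lambda-\kappa)u_k\to0.$$
Interval projections give $\mu=\kappa=\lambda$, a contradiction. ∎

## 6. Proof of Theorem A

We choose $(F_n)$ and $D$ so that the functional $\lambda I+K\mapsto\lambda$ is given by a tensor.

**Sign vectors.** Take disjoint sets $A_k$ with $|A_k|=2^k$, $k\ge1$. Put $\Omega_0=\varnothing$. There are a constant $C$ and indexed families $\Omega_k$, each consisting of $2^{k+2}$ sign vectors on $A_k\cup A_{k+1}$, with two properties:

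1. The average of $\omega_a\omega_b$ over $\omega\in\Omega_k$ is $0$ for distinct $a,b\in A_k\cup A_{k+1}$.
2. Differently indexed members $\omega,\omega'$ of $\Omega_{k-1}\sqcup\Omega_k$ satisfy $\big|2^{-k}\sum_{a\in A_k}\omega_a\omega'_a\big|\le C2^{-k/3}$.

To see this, independently for each $k$, assign distinct random columns of a Hadamard matrix of order $2^{k+2}$ to the points of $A_k\cup A_{k+1}$. Multiply these columns by independent random signs, and let $\Omega_k$ be the rows. Property 1 always holds.

The summands in property 2 are either independent signs or a sample without replacement from a balanced set of signs. By Hoeffding's inequality [11], in both cases the mean of $N$ terms exceeds $t$ in modulus with probability at most $2e^{-Nt^2/2}$. The total probability of failure is thus at most
$$\sum_k2^{2k+7}\exp(-C^22^{k/3}/2),$$
which is less than one for large $C$.

Extend each $\omega$ by zero. On $Z=c_{00}(\bigcup_kA_k)$, put $\|z\|_Z=\sup_\omega|\langle\omega,z\rangle|$. Then $\|e_a\|_Z=1$, and property 1 gives $|z_a|\le\|z\|_Z$. Define
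$$t_k=2^{-k}\sum_{a\in A_k}e_a\otimes e_a^*,\qquad
u_\omega=2^{-k-1}\sum_{a\in A_{k+1}}\omega_ae_a-2^{-k}\sum_{a\in A_k}\omega_ae_a\quad(\omega\in\Omega_k).$$
Since $\langle\omega,u_\omega\rangle=0$, the two properties give
$$t_{k+1}-t_k=\frac1{|\Omega_k|}\sum_{\omega\in\Omega_k}u_\omega\otimes\omega,\qquad\|u_\omega\|_Z\le2C2^{-k/3}.\tag{6.1}$$

**The subspace $D$.** Group the sets $A_k$ into consecutive nonempty finite unions $B_1,B_2,\dots$ so that the following holds. For each $n$ and $z\in Z$, some $z'$ supported in $B_1\cup\dots\cup B_{n+1}$ agrees with $z$ on $B_1\cup\dots\cup B_n$ and satisfies $\|z'\|_Z\le\sqrt2\|z\|_Z$.

This can be arranged recursively. The restrictions to $B_1\cup\dots\cup B_n$ form a finite-dimensional quotient of $Z$. Its unit ball lies in the convex hull of the images of finitely many vectors of norm at most $\sqrt2$. Choose $B_{n+1}$ large enough to cover the rest of their supports.

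Let $F_n$ be the space of restrictions to $B_n\cup B_{n+1}$, with the quotient norm from $Z$. Identify $Z$ with a subspace $D\subset\mathcal C$ by
$$z\mapsto(z|_{B_n\cup B_{n+1}})_n.$$

To verify (Cut), let $x\in D$. Choose $z$ agreeing with $x$ on $B_n\cup B_{n+1}$ with $\|z\|_Z\le\sqrt2\|x(n)\|$, and take $z'$ as above. Define $C_nx$ to equal $x$ on $B_1\cup\dots\cup B_n$, to equal $z'$ on $B_{n+1}$, and to vanish afterwards.

The $F_k$-coordinates of $C_nx$ equal those of $x$ for $k<n$ and vanish for $k>n+1$. For $k=n,n+1$ they are restrictions of $z'$, so each has norm at most $2\|x(n)\|$. This proves (Cut).

**The tensor.** Let $X=X_D$. Each $\omega$ and each $e_a^*$ factors contractively through a single $F_n$, so it has norm at most one on $X$. Each $e_a$ has at most two nonzero $F_n$-coordinates, and each $u_\omega$ has at most three. Thus $\|e_a\|\le2$ and $\|u_\omega\|\le6C2^{-k/3}$ for $\omega\in\Omega_k$.

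By (6.1), $(t_k)$ converges to some $\tau\in X\widehat\otimes_\pi X^*$. Clearly $\langle I,\tau\rangle=1$. The vectors $e_a$ are weakly null by Lemma 5.2. So for compact $K$,
$$|\langle K,t_k\rangle|\le\max_{a\in A_k}\|Ke_a\|\to0.$$
By Theorem 3.1, $T-\langle T,\tau\rangle I$ is therefore compact for every $T\in\mathcal L(X)$. Lemma 2.1 shows that $\mathcal L(X)$ is reflexive. ∎

## 7. Proof of Theorem C

This section is independent of Sections 3–6.

### 7.1. The spaces

Let $G=G_1\times G_2$, where each factor is the nonamenable group $\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$. Choose $\chi:G\to\{\pm1\}$ such that, for every $a\ne1$, we have $\chi(g)\ne\chi(ga)$ for infinitely many $g$. Independent random signs do this almost surely.

Consider seven linear involutions $S$: the maps $e_g\mapsto e_{sg}$ for the six standard generators $s$ of $G$, and the map $e_g\mapsto\chi(g)e_g$. The fourteen projections $(I\pm S)/2$ are symmetric and are contractive on every $\ell_p(G)$. List them with period fourteen as $(P_k)$, with $P_{k+1}=I-P_k$ for odd $k$.

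Put $M_k=2^{6^k}$. For a sequence $u=(u_k)$ in $\ell_{4/3}(G)$, set
$$p_k(u)=M_k^{-3}\|u_k\|_{4/3},\qquad q_k(u)=M_k\|u_k\|_4,$$
$$\|u\|=\Big(\sum_k\big(p_k(u)^8+q_k(u)^8\big)\Big)^{1/8},\qquad
\rho(u)=\sum_k2^{-k}\big(p_k(u)^{4/3}+q_k(u)^4\big).$$
Let $\mathcal U$ consist of the sequences of finite norm with $u_k\in P_k\ell_{4/3}$. Define $\mathcal V$ in the same way using $I-P_k$. Both are closed subspaces of an $\ell_8$-sum of copies of $\ell_{4/3}$ and $\ell_4$. Hence they are superreflexive and have Rademacher type $4/3$.

The map $\Sigma u=\sum_ku_k$ is bounded into $\ell_4(G)$. Let $E=\Sigma\mathcal U$ and $E'=\Sigma\mathcal V$, with the quotient norms. Writing $x=P_kx+P_{k+1}x$ for odd $k$ gives
$$\max\{\|x\|_E,\|x\|_{E'}\}\le2M_k^{-3}\|x\|_{4/3}+2M_{k+1}\|x\|_4.\tag{7.1}$$
In particular, $(e_g)$ is weakly null in both spaces.

For $u\in\mathcal U$ and $v\in\mathcal V$ we have $\langle u_k,v_k\rangle=0$. For $k<l$, the Hölder and Young inequalities give
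$$|\langle u_k,v_l\rangle|\le M_l^{-1/2}p_k(u)q_l(v)\le2^{-k-l}\big(p_k(u)^{4/3}+q_l(v)^4\big).$$
The case $k>l$ is symmetric. So $\beta(\Sigma u,\Sigma v)=\sum_{k,l}\langle u_k,v_l\rangle$ converges absolutely, and
$$|\beta(\Sigma u,\Sigma v)|\le\rho(u)+\rho(v).\tag{7.2}$$
Summing first in $k$, or first in $l$, shows that $\beta$ is well defined on $E\times E'$. It is bounded, and $\beta(e_g,e_h)=\langle e_g,e_h\rangle$. Hence it is not compact.

### 7.2. All bilinear forms

For $\phi:G\to\mathbb R$, put $\|\nabla\phi\|_t=\sum_s\|\phi(s\,\cdot)-\phi\|_t$, summing over the six generators. We need the following standard fact about products of groups.

**Lemma 7.1.** *Let $1\le t<\infty$. If $\phi$ is bounded and $\|\nabla\phi\|_t<\infty$, there is a constant $c$ with $\|\phi-c\|_t\le C_t\|\nabla\phi\|_t$, where $C_t$ depends only on $t$.*

*Proof.* Nonamenability of $G_1$, applied on each coset, gives
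$$\|\psi\|_t\le C\sum_s\|\psi(s\,\cdot)-\psi\|_t\qquad(\psi\in\ell_t(G)),$$
where $s$ runs over the three generators of $G_1$. For $z\in G_2$, the function $\phi-\phi(z\,\cdot)$ lies in $\ell_t$ by telescoping. Since $z$ commutes with $G_1$, its norm is at most $2C\|\nabla\phi\|_t$.

Choose distinct $z_n\in G_2$ such that $\phi(z_n\,\cdot)$ converges pointwise to some $\psi$. Then $\psi$ is $G_1$-invariant, and $\|\phi-\psi\|_t\le2C\|\nabla\phi\|_t$ by Fatou's lemma. For each generator $s$, the function $\psi(s\,\cdot)-\psi$ is $G_1$-invariant and belongs to $\ell_t$, so it vanishes. Thus $\psi$ is constant. ∎

**Proposition 7.2.** *There are finite constants $C,t\geq1$ with the following property. For each bounded form $b$ on $E\times E'$ there is a scalar $\lambda(b)$ such that $b-\lambda(b)\beta$ is compact and, for all distinct $g_1,\dots,g_n$,*
$$\Big|\lambda(b)-\frac1n\sum_{i=1}^nb(e_{g_i},e_{g_i})\Big|\le Cn^{-1/t}\|b\|.\tag{7.3}$$

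*Proof.* *Step 1: estimates on matchings.* A *matching* is a family of pairs $(g_i,h_i)$ with the $g_i$ distinct and the $h_i$ distinct. For a matching of size $L_k=M_k^8$ and any signs,
$$\Big\|P_k\sum_i\pm e_{g_i}\Big\|_E\le2M_k^3,\qquad \Big\|(I-P_k)\sum_i\pm e_{h_i}\Big\|_{E'}\le2M_k^3.$$
Averaging over signs gives
$$\sum_i|b(P_ke_{g_i},(I-P_k)e_{h_i})|\le4\|b\|L_k^{3/4}.$$
So on any matching, the $L_k$-th largest such entry is at most $4\|b\|L_k^{-1/4}$. Now $P_{k+14}=P_k$ and $L_{k+14}=L_k^{6^{14}}$. Hence for every $n$, the $n$-th largest entry is at most $C\|b\|n^{-\theta}$, where $\theta=6^{-14}/4$.

Put $t=2/\theta$. For each of the seven involutions, with $P_\pm=(I\pm S)/2$, define
$$\Delta_S(g,h)=b(Se_g,Se_h)-b(e_g,e_h)=-2b(P_+e_g,P_-e_h)-2b(P_-e_g,P_+e_h).$$
Its $\ell_t$-norm on every matching is at most $C\|b\|$. Its rows and columns tend to zero, because $(e_g)$ is weakly null. An infinite subset of $G^2$ with finite rows and columns contains an infinite matching. Therefore $\Delta_S\in c_0(G^2)$.

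*Step 2: the matrix of $b$.* Put $\phi_a(g)=b(e_g,e_{ga})$. By Step 1, $\|\nabla\phi_a\|_t\le C\|b\|$, and $\|\nabla\phi_a\|_\infty\to0$ as $a\to\infty$. Thus $\|\nabla\phi_a\|_{2t}\to0$. Lemma 7.1, with exponents $t$ and $2t$, gives constants $c_a$ such that
$$\|\phi_a-c_a\|_t\le C\|b\|,\qquad\|\phi_a-c_a\|_\infty\to0\quad(a\to\infty).$$
For $a\ne1$, the function $\Delta_S$ associated with $\chi$ equals $-2\phi_a(g)$ at infinitely many pairs $(g,ga)$. Hence $c_a=0$.

Set $\lambda(b)=c_1$. Hölder's inequality gives (7.3), and the matrix of $b_0=b-\lambda(b)\beta$ belongs to $c_0(G^2)$.

*Step 3: compactness of $b_0$.* Lift $b_0$ to $\mathcal U\times\mathcal V$. We claim that its norm, restricted to those $u$ supported in $k>K$, tends to zero as $K\to\infty$. Otherwise there are $\varepsilon>0$, unit vectors $u^i$ with disjoint $k$-supports, and unit vectors $v^i$ such that $b_0(\Sigma u^i,\Sigma v^i)\ge\varepsilon$. Averaging over signs and using type $4/3$ gives $\varepsilon n\le C\|b_0\|n^{1/8}n^{3/4}$ for all $n$, which is impossible. The same claim holds in the second variable.

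Let $(x_n),(y_n)$ be weakly null in $E,E'$. After passing to subsequences, they have weakly null lifts: take weakly convergent bounded lifts and subtract their limits. By the claim, truncating these lifts at a large fixed $K$ changes $b_0(x_n,y_n)$ by a uniformly small amount. So it suffices to treat sequences that are bounded in $\ell_{4/3}(G)$ and coordinatewise null.

For such sequences, the coordinates of modulus less than $\eta$ have $\ell_4$-norm $O(\eta^{2/3})$. By (7.1), deleting them causes an error in $E$ and $E'$ that tends to zero uniformly as $\eta\to0$. The remaining vectors have boundedly many bounded coordinates, and their supports eventually avoid each finite set. By Step 2, $b_0$ tends to zero on them. Thus $b_0$ is compact. ∎

Enumerate $G$ as $(g_i)$. By (7.3), the tensors $n^{-1}\sum_{i\le n}e_{g_i}\otimes e_{g_i}$ converge in projective norm to a tensor representing $\lambda$. So $\mathcal L(E,E'^*)$ is reflexive by Lemma 2.1. It remains to choose equivalent norms for which every form attains its norm.

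### 7.3. Norm attainment

Put $\Phi(u)=\|u\|+\rho(u)$ on $\mathcal U$ and on $\mathcal V$. It is even and convex, and it is $L$-Lipschitz on the ball of radius two for some $L\ge1$.

For weakly null $(w_n)$ in $\ell_p$, $1<p<\infty$, we have $\|x+w_n\|_p^p-\|w_n\|_p^p\to\|x\|_p^p$. Apply this to each term of $\rho$, and use dominated convergence and weak lower semicontinuity of the norm. We obtain
$$u^n\to u\text{ weakly},\quad\Phi(u^n)\le1,\quad\rho(u^n-u)\to\alpha
\quad\Longrightarrow\quad\Phi(u)\le1-\alpha.\tag{7.4}$$

Let $R\ge1$, and choose $N$ with $N^{-1/t}\le R^{-2}$. Give $E$ the norm $|\cdot|$ whose closed unit ball is
$$B=\Sigma\{u\in\mathcal U:\Phi(u)\le1\}+R\operatorname{conv}\{\pm e_{g_1},\dots,\pm e_{g_N}\}.$$
Renorm $E'$ in the same way, with ball $B'$. The constants $C_1,C_2$ below do not depend on $R$ or $N$.

In terms of the old unit ball, $\frac13B_E\subset B\subset C_1RB_E$, and likewise for $B'$. Let $b$ have norm one for the new norms. Its old norm is at most $9$, and $|b(e_{g_i},e_{g_i})|\le R^{-2}$ for $i\le N$. So (7.3) gives
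$$|\lambda(b)|\le C_2R^{-2}.$$
Put $\kappa=(LC_1R)^{-1}$, and fix $R$ so large that $C_2R^{-2}<\kappa/2$.

Choose $x_n\in B$ and $y_n\in B'$ with $b(x_n,y_n)\to1$. Write $x_n=\Sigma u^n+z_n$ as in the definition of $B$. Pass to a subsequence such that $u^n\to u$ weakly, $z_n\to z$ in norm, and $\rho(u^n-u)\to\alpha$. Put $x=\Sigma u+z$.

By (7.4), $x+(\alpha/L)B_E\subset B$. Hence $x+\kappa\alpha B\subset B$, and so $|x|\le1-\kappa\alpha$. In the same way we obtain a weak limit $y$ of $(y_n)$ and a number $\alpha'\ge0$ with $|y|\le1-\kappa\alpha'$.

By (2.1) and (7.2),
$$1\le b(x,y)+|\lambda(b)|(\alpha+\alpha')\le1-\Big(\frac\kappa2-C_2R^{-2}\Big)(\alpha+\alpha').$$
Therefore $\alpha=\alpha'=0$ and $b(x,y)=1$. Taking $Y=(E',|\cdot|)^*$, and letting $J$ be the operator defined by $\beta$, proves Theorem C. ∎
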